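\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{corollary}[prop]{Corollary}
\newcommand{\ep}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Analyticity of the $\Phi^4_2$ and $\Phi^4_3$ Theories\\ up to the Critical Point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
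Constructive expansions show that the $\phi^4$ theories in two and three dimensions depend analytically on the coupling constant when it is small. We remove the smallness assumption. In the continuum and in infinite volume, the pressure and all Schwinger functions are jointly analytic in the mass parameter and the external field, except on the half-line of zero field which starts at the critical point. The pressure is singular at every point of that half-line. In two dimensions it follows that a regularized Borel integral of the Feynman series converges to the exact Schwinger functions at every subcritical coupling, and that the series determines the theory throughout the phase diagram.
\end{abstract}

\section{Introduction}

The multiscale loop vertex expansion of Rivasseau and Wang \cite{RW} proves that the free energy of the $\phi^4_2$ theory in a unit square is analytic and Borel summable in a small cardioid of couplings. It was recently extended to cumulants \cite{Riv}. In infinite volume, Borel summability goes back to \cite{EMS} for $\phi^4_2$ and to \cite{MS} for $\phi^4_3$. Such theorems say that the Feynman graphs determine the non-perturbative theory. All of them require a small coupling.

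How far do the graphs determine the theory? In practice the series is resummed all the way to the critical point; see \cite{SSV} and the references there. This presupposes that the Borel sum has no singularity on the positive axis before the phase transition. Correlation inequalities give much information in the symmetric phase, for instance bounds on critical exponents \cite{GJ} and a log-Sobolev inequality \cite{BD}. But decay of correlations does not by itself imply analyticity, as Griffiths singularities show \cite{Gr}. The Lee--Yang theorem \cite{SG} gives analyticity in a non-zero external field at fixed real coupling, and the expansion of \cite{Sp} needs a large field. For the Ising model, analyticity up to the critical temperature in every dimension was proved by Ott \cite{Ott}; see also \cite{DSS,DG}. These proofs use bounded spins on a fixed lattice. To our knowledge the question has remained open for $\phi^4_2$ and $\phi^4_3$.

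In this paper we settle it. Let $\mu$ be the mass parameter, $h$ the external field, and $\mu_c$ the point where the susceptibility diverges. Theorem \ref{main} states that the singular set of the pressure is exactly $\{h=0,\ \mu\le\mu_c\}$, and that all Schwinger functions are analytic outside this set. Corollary \ref{borel} then recovers $\phi^4_2$ from its Feynman series, at any subcritical coupling, by an explicit formula.

We expand around the interacting measure itself. The expansion is indexed by trees. It is a signed version of the sampling recursion of Anand and Jerrum \cite{AJ}, and it converges under a finite-size mixing condition of the type introduced in \cite{DS}. The main work is to prove this condition uniformly in the ultraviolet cutoff and for very large boundary values. We use a real intermediate field, which trades mass for a random external field, together with the inequality of Ding, Song and Sun \cite{DSS}. Bauerschmidt and Dagallier \cite{BD} combined these two tools to prove their log-Sobolev inequality. Here they yield a nonlinear resolvent inequality, from which we deduce that the interaction screens the boundary values. This is a static counterpart of the coming down from infinity of the stochastic dynamics \cite{MW}.

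Three limitations should be noted. We do not prove analyticity in $\mu$ of the pure phases \emph{along} the singular half-line. We do not prove that the Borel integral converges without regularization. Finally, Corollary \ref{borel} is stated only for $d=2$, because \cite{MS} uses another ultraviolet regularization, which we do not compare with the one used here.

\section{The Model and its Correlation Inequalities}

Let $d\in\{2,3\}$, let $\ep$ be a small negative power of $2$ and $L$ an even integer. We identify the torus $\Lambda=(\ep\mathbb Z/L\mathbb Z)^d$ with a subset of $[-L/2,L/2)^d$. We write $\int$ for $\ep^d\sum_{x\in\Lambda}$ and $\phi(f)=\int f\phi$. Distances are taken in the sup norm. The unit cubes $v+[0,1)^d$, $v\in\mathbb Z^d$, are called \emph{blocks}.

Let $C=(-\Delta+1)^{-1}$ on the infinite lattice $\ep\mathbb Z^d$ and $c_\ep=C(0)$. The counterterm is $a_\ep=-3c_\ep$ if $d=2$, and $a_\ep=-3c_\ep+6\|C\|_3^3$ if $d=3$. For a mass $V$ and a field $J$, both functions on $\Lambda$, put
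\begin{equation}
Z(V,J)=\int\prod_x d\phi_x\,\exp\Big(-\int\Big[\tfrac12\phi(-\Delta\phi)+\tfrac14\phi^4+\tfrac12a_\ep\phi^2+\tfrac12V(\phi^2-c_\ep)-J\phi\Big]\Big).
\end{equation}
For real $V,J$ let $\nu_{V,J}$ be the corresponding probability measure, and
\[
u_{V,J}(x)=\la\phi_x\ra_{V,J},\qquad \Gamma_{V,J}(x,y)=\la\phi_x;\phi_y\ra_{V,J},\qquad G_V=\Gamma_{V,0}.
\]
Kernels act by $Gf(x)=\int G(x,y)f(y)dy$, and inequalities between functions or kernels are pointwise. For constant $\mu,h$ we write $m_\mu(h)=u_{\mu,h}$, $\chi_\mu(h)=\partial_hm_\mu(h)$ and $\chi_\mu=\chi_\mu(0)=\|G_\mu\|_1$. The quartic coupling has been scaled to $1$, so that weak coupling means $\mu\to+\infty$.

The symbols $O(1)$ and $c$ stand for positive constants. They may depend on the parameters declared fixed, but never on $\ep$ or $L$.

\subsection{The Continuum Limit}

Let $\cX$ be the Banach space of continuous $f:\mathbb R^d\to\mathbb C$ with $\|f\|=\sum_v\sup_v|f|<\infty$, the sum running over blocks. The pressure and the generating function of the connected Schwinger functions are
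\begin{equation}
p_L(\mu,h)=\lim_{\ep\to0}L^{-d}\log\frac{Z(\mu,h)}{Z(0,0)},\qquad
\cW_L(\mu,h;f)=\lim_{\ep\to0}\log\frac{Z(\mu,h+f)}{Z(\mu,h)}.
\end{equation}
Convergence of the lattice approximation is classical \cite{Si,Park}, but a subsequence is enough for us. By Lemma \ref{local} below, the convex functions $\log[Z(\mu,J)/Z(0,0)]$ are locally bounded, uniformly in $\ep$. Hence there are sequences $\ep\to0$ along which they converge for all $L$, all real $\mu$ and all real continuous $J$. We fix any such sequence. By Vitali's theorem the ratios $Z(\mu,J)/Z(0,0)$ and their derivatives then converge for complex $\mu,J$ as well. The critical point is
\begin{equation}
\mu_c=\inf\Big\{\mu:\ \limsup_{L\to\infty}\,\lim_{\ep\to0}\chi_\mu<\infty\Big\}.
\end{equation}
One has $\mu_c<\infty$ by Lemma \ref{twopoint}, and $\mu_c>-\infty$ by \cite{GJS2,FSS}.

\subsection{Known Inequalities}

By \cite{SG}, $\nu_{V,J}$ is a limit as $N\to\infty$ of ferromagnetic Ising models, with $\phi_x=(3\ep^d)^{-1/4}N^{-3/4}\sum_{i=1}^N\sigma_{x,i}$. The following properties pass to the limit. They also hold when $\phi$ is set to zero on some sites, which amounts to taking $V=+\infty$ there.

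\begin{itemize}
\item \emph{Griffiths.} For $J\ge0$ the moments of $\phi$ are non-negative. They increase with $J$, and decrease with $V$ and with the coefficient of $\phi^4$.

\item \emph{FKG.} $\nu_{V,J}$ is stochastically increasing in the real field $J$, and $\Gamma_{V,J}\ge0$.

\item \emph{GHS.} $\Gamma_{V,J}$ is decreasing in $J\ge0$. Hence for fields $h,k\ge0$,
\begin{equation}\label{ghs}
\Gamma_{V,k}k\le u_{V,k}\le G_Vk,\qquad u_{V,h+k}\le u_{V,h}+\Gamma_{V,h}k,\qquad u_{V,h+k}\le u_{V,h}+u_{V,k}.
\end{equation}

\item \emph{Ding--Song--Sun} \cite[Theorem 1.1]{DSS}. For every real field $J$ and every field $k\ge0$,
\begin{equation}\label{dss}
u_{V,J+k}-u_{V,J-k}\le2u_{V,k}.
\end{equation}

\item \emph{Lee--Yang.} If $V$ is real and $\Re J>0$, then $Z(V,J)\ne0$ and $\Re u_{V,J}\ge0$. For the second statement, write the Ising partition function as $Z_+e^{h_i}+Z_-e^{-h_i}$. It has no zero for $\Re h_i>0$, so $|Z_-|\le|Z_+|$ and $\Re\la\sigma_i\ra\ge0$.

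\item \emph{Tree bound.} For $J\ge0$,
\begin{equation}\label{tree}
-\la\phi_x;\phi_y;\phi_z\ra\le6\int\la\phi_x\phi_w\ra\la\phi_y\phi_w\ra\la\phi_z\phi_w\ra\la\phi_w\ra\,dw .
\end{equation}
\end{itemize}

To obtain \eqref{tree}, represent the field by a ghost spin $g$. Apply Aizenman's bound $|U_4(i_1,\dots,i_4)|\le2\sum_w\prod_n\la\sigma_{i_n}\sigma_w\ra$ on the zero-field Ursell function \cite{Aiz} to $(i,j,k,g)$. We have $U_4(i,j,k,g)=\la\sigma_i;\sigma_j;\sigma_k\ra-2\la\sigma_i\ra\la\sigma_j\ra\la\sigma_k\ra$, and the last product cancels the term $w=g$. The sum over the $N$ spins of a site gives the factor $3\ep^d$.

Renormalization enters through a single estimate. It is due to Brydges, Fr\"ohlich and Sokal \cite[Section 6]{BFS}, and is proved on the torus in \cite[Section 4]{BD}. Let $C_t=(-\Delta+t)^{-1}$ on $\Lambda$. There is $t_0$ such that
\begin{equation}\label{bfs}
\|G_t-C_t\|_1+\|G_t-C_t\|_\infty\le O(1)\qquad\text{for all constant }t\ge t_0 .
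\end{equation}
The counterterm of \cite{BD} differs from $a_\ep$ by a bounded amount. This is harmless, since $G_t$ is monotone in $t$.

\subsection{A Real Intermediate Field}

The next lemma is a nonlinear relative of the Simon--Lieb inequality.

\begin{lemma}\label{resolvent}
For any real function $V$ and any functions $U,h,K\ge0$,
\begin{align}
u_{V,h}&\le u_{V+U,K}+\Gamma_{V+U,K}\,(h+Uu_{V,h}),\label{res}\\
G_V&\le G_{V+U}+G_{V+U}\,U\,G_V.\label{linres}
\end{align}
\end{lemma}

\begin{proof}
By FKG we can couple $\phi^\pm\sim\nu_{V,\pm h}$ so that $\phi^+\ge\phi^-$. Let the $\xi_x$ be independent centred Gaussians of variance $\ep^{-d}$, and put $y^\pm=U\phi^\pm+\sqrt U\xi$. By Bayes' formula the law of $\phi^\pm$ given $y^\pm$ is $\nu_{V+U,\,y^\pm\pm h}$. Hence \eqref{dss} gives
\[
2u_{V,h}=\E\big[u_{V+U,\,y^++h}-u_{V+U,\,y^--h}\big]\le2\,\E\,u_{V+U,k},\qquad k=h+\tfrac12U(\phi^+-\phi^-)\ge0 .
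\]
Now $u_{V+U,k}\le u_{V+U,K+k}\le u_{V+U,K}+\Gamma_{V+U,K}k$ and $\E k=h+Uu_{V,h}$. This proves \eqref{res}. Taking $K=0$ and $h\to0$ gives \eqref{linres}.
\end{proof}

\section{The Tree Expansion}\label{expansion}

Let $P$ be a probability measure on configurations $(\omega_v)$ indexed by the blocks of $\Lambda$. Each $\omega_v$ lies in a finite-dimensional compact cube containing $0$. We assume that the density of $P$ is a product of positive continuous factors, each depending on at most two adjacent blocks.

A \emph{pinning} $\eta$ is an assignment of values to a set $Q$ of blocks. We write $P_v^\eta$ for the conditional law of $\omega_v$, which is a Dirac mass if $v\in Q$. Fix an integer $R$ with $2R+2<L$. Let $N_v$ be the set of blocks $w$ with $|w-v|\le R$, let $\partial N_v$ be the shell $|w-v|=R$, and put
\[
D=|\partial N_v|,\qquad \delta=\frac1{100D}.
\]
We say that $P$ is \emph{$(R,M)$-mixing} if the following holds. For every $v$, every $Q$ with $\partial N_v\subset Q\subset N_v\setminus\{v\}$, and all pinnings $\eta,\eta'$ of $Q$ which agree outside $\partial N_v$,
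\begin{equation}\label{mix}
\|P_v^\eta-P_v^{\eta'}\|\le\delta,\qquad \int\Big(\frac{dP_v^\eta}{dP_v^{\eta'}}\Big)^2dP_v^{\eta'}\le M^2 .
\end{equation}
The norm of a signed measure is the total mass of its absolute value.

\begin{prop}\label{cluster}
There are $\theta,a>0$, depending only on $d,R,M$, with the following property. Let $P$ be $(R,M)$-mixing, and let $F_v(\omega_v)$ be continuous complex functions such that $\E_P\prod_{v\in A}|F_v|^2\le\theta^{2|A|}$ for every set $A$ of blocks. Then
\begin{equation}\label{clus}
\E_P\prod_v(1+F_v)=\exp\sum_X\Phi(X),\qquad \sum_{X\ni v}|\Phi(X)|\,e^{a|X|}\le a\quad\text{for all }v,
\end{equation}
where $X$ runs over connected sets of blocks. The term $\Phi(X)$ is determined by the $F_v$, the factors of the density and the lexicographic order, all restricted to $X$. It is holomorphic in any parameter on which the $F_v$ depend holomorphically.
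\end{prop}

\begin{proof}
\emph{Expansion of one conditional law.} Let $w_1,\dots,w_D$ be the blocks of $\partial N_v$. Write $P_v^{\eta,\tau}$ when the unpinned ones among them are given the additional values $\tau$. By the Markov property $P_v^{\eta,\tau}$ depends only on data in $N_v$. For any pinning $\eta$,
\begin{equation}\label{rec}
P_v^\eta=P_v^{\eta,0}+\int\prod_{i=1}^DP_{w_i}^{\eta,\tau_1,\dots,\tau_{i-1}}(d\tau_i)\,\big(P_v^{\eta,\tau}-P_v^{\eta,0}\big).
\end{equation}
We iterate this identity. A tree $T$ rooted at $v$ is either a leaf, or a list $(T_1,\dots,T_D)$ of trees rooted at $w_1,\dots,w_D$. Let $n(T)$ be the number of nodes which are not leaves, and $\supp T$ the union of the $N_w$ over all nodes $w$. There are at most $(eD)^n$ trees with a given root and $n(T)=n$. Put $K_T^\eta=P_v^{\eta,0}$ for a leaf, and otherwise
\[
K_T^\eta=\int\prod_{i=1}^DK_{T_i}^{\eta,\tau_1,\dots,\tau_{i-1}}(d\tau_i)\,\big(P_v^{\eta,\tau}-P_v^{\eta,0}\big).
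\]
By induction $\|K_T^\eta\|\le\delta^{n(T)}$, and $K_T^\eta$ depends only on the restriction of $(Q,\eta)$ to $\supp T$. After $k$ iterations of \eqref{rec}, the terms which still contain an unexpanded law have total norm at most $\sum_{n\ge k}(eD\delta)^n$, which tends to $0$. Hence $P_v^\eta=\sum_TK_T^\eta$.

If $v\notin Q$, then $P_v^\eta$ is a mixture of the laws $P_v^{\eta,\tau'}$. By \eqref{mix} and the convexity of $q\mapsto1/q$, each $P_v^{\eta,\tau}$ has a density of norm at most $M$ in $L^2(P_v^\eta)$. Therefore
\begin{equation}\label{dens}
\big\|dK_T^\eta/dP_v^\eta\big\|_{L^2(P_v^\eta)}\le2M\delta^{n(T)-1}.
\end{equation}

\emph{Polymers.} Expand $\prod_v(1+F_v)=\sum_A\prod_{v\in A}F_v$. Write the law of $(\omega_v)_{v\in A}$ as a product of successive conditional laws in lexicographic order, and expand each of them. We get a sum over $A$ and over trees $(T_v)_{v\in A}$. Each term is the $P$-expectation of $\prod_{v\in A}F_v$ times the product of the densities in \eqref{dens}. Apply the Cauchy--Schwarz inequality, and integrate the squared densities in reverse order. The term is then bounded by
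\[
\prod_{v\in A}2M\theta\,\delta^{n(T_v)-1}.
\]
Call two trees neighbours if their supports meet. By the locality of $K_T^\eta$, each term factorizes over the connected families of trees. Let $z(X)$ be the sum of the terms of all connected families with total support $X$. Then $\E_P\prod(1+F_v)$ is the partition function of a gas of disjoint polymers with activities $z(X)$.

\emph{Convergence.} Take $a=D^{-1}(2R+1)^{-d}$, so that $a|\supp T|\le1+n(T)$. For a given block $w$, summing over all roots,
\[
\sum_{T:\,w\in\supp T}2M\theta\,\delta^{n(T)-1}e^{3a|\supp T|}\le\frac{2M\theta e^3}{a\delta}\sum_{n\ge0}(1+n)(e^4D\delta)^n\le a
\]
if $\theta$ is small, because $e^4<100$. Give each tree $T$ the weight $2M\theta\delta^{n(T)-1}e^{2a|\supp T|}$. Consider the connected families containing a given $T$, and sum the product of the weights of their other members. By the last bound and induction on the depth of a spanning tree of the family, this sum is at most $e^{a|\supp T|}$. Hence $\sum_{X\ni w}|z(X)|e^{2a|X|}\le a$. This is the criterion of Koteck\'y and Preiss \cite{KP}. Their theorem gives \eqref{clus}, with $\Phi(X)$ the sum over the clusters of total support $X$.
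\end{proof}

We apply the expansion to $\nu_{\mu,h}$ conditioned on the event
\[
\cE=\{|\phi_x|\le\ep^{-4}\text{ for all }x\},
\]
with $\omega_v$ the restriction of $\phi$ to the block $v$. We shall see that it converges uniformly in both cutoffs if $\mu>\mu_c$, and also if $h$ is large. The Lee--Yang theorem covers the remaining non-zero fields. The result is the following.

\begin{theorem}\label{main}
Let $d\in\{2,3\}$ and $\cD=\mathbb R^2\setminus\{(\mu,0):\mu\le\mu_c\}$. For every $(\mu_0,h_0)\in\cD$ there is $\rho>0$ such that, for large $L$, the functions $p_L$ and $\cW_L$ extend holomorphically to
\[
\{(\mu,h,f)\in\mathbb C^2\times\cX:\ |\mu-\mu_0|<\rho,\ |h-h_0|<\rho,\ \|f\|<\rho\}.
\]
They are bounded there uniformly in $L$, and converge as $L\to\infty$. In particular the infinite-volume pressure $p$ and all Schwinger functions are real analytic in $\cD$. The pressure is not analytic at any point of $\mathbb R^2\setminus\cD$.
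\end{theorem}

For $d=2$, consider the action $\int\frac12(\nabla\phi)^2+\frac12\phi^2+\frac\lambda4{:}\phi^4{:}$, Wick ordered with respect to the unit mass. Up to a factor $2$ in $\lambda$ it is the action of \cite{RW}. The dilation $x\to\sqrt\lambda\,x$ turns it into our model at $h=0$, with mass parameter and test functions
\begin{equation}\label{scaling}
\mu(\lambda)=\frac1\lambda-\frac3{4\pi}\log\lambda,\qquad f_\lambda(x)=\lambda^{-1}f(x/\sqrt\lambda).
\end{equation}
The function $\mu(\lambda)$ decreases from $+\infty$ to $-\infty$. The critical coupling $\lambda_c$ is defined by $\mu(\lambda_c)=\mu_c$.

\begin{corollary}\label{borel}
Let $d=2$, and let $S(\lambda)=\la\phi(f_1)\cdots\phi(f_n)\ra$ be an infinite-volume Schwinger function, the $f_i$ being Hermite functions. Let $\sum s_k\lambda^k$ be its Feynman series, and $\cB(t)$ the continuation of $\sum s_kt^k/k!$ to $t\ge0$. Then $S$ is analytic on $(0,\lambda_c)$, and
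\begin{equation}\label{sum}
S(\lambda)=\lim_{\gamma\downarrow0}\ \frac1\lambda\int_0^\infty e^{-t/\lambda}\,t^{-\gamma t}\,\cB(t)\,dt\qquad\text{for all }0<\lambda<\lambda_c .
\end{equation}
Moreover, these Feynman series determine all Schwinger functions at every point of $\cD$, and hence their limits $h\to0^\pm$ for $\mu\le\mu_c$.
\end{corollary}

\section{The Bounds}

\subsection{The Two-Point Function}

For large $t$ put $g=t^{(d-4)/2}$, which is the effective coupling at mass $t$.

\begin{lemma}\label{twopoint}
After increasing $t_0$, the following hold for $t\ge t_0$, with $e_t=O(1)\,t^{(d-2)/2}\log t$:
\begin{gather}
a_\ep+3G_t(0)-6\|G_t\|_3^3\ge-e_t,\qquad \chi_t\le\frac1{t-e_t}\le\frac2t,\qquad \|G_t\|_2^2\le O(1)g,\label{uv}\\
\int|x|^2G_t(x)\,dx\le\frac{O(1)}{t^2},\qquad\quad \int e^{c\sqrt t|x|}G_t(x)\,dx\le\frac{O(1)}t\quad\text{if }t\le\ep^{-2}.\label{decay}
\end{gather}
The first bound in \eqref{decay} needs no upper restriction on $t$. Furthermore, if $\mu,\bar\chi$ are fixed and $\chi_\mu\le\bar\chi$, then $\int e^{c|x|}G_\mu(x)dx\le O(1)$.
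\end{lemma}

\begin{proof}
The Fourier representation gives $C_t(0)\ge c_\ep-O(1)t^{(d-2)/2}\log t$ and $\|C_t\|_2^2\le O(1)g$. By \eqref{bfs} and the method of images, $G_t\le C+E$ on the fundamental cube, with $E$ bounded in $L^1\cap L^\infty$. Since $\|C\|_1$ and $\|C\|_2$ are bounded, $\|G_t\|_3^3\le\|C\|_3^3+O(1)$; for $d=2$, $\|C\|_3$ is bounded too. Together with \eqref{bfs} at $x=0$, this proves the first bound in \eqref{uv}.

For a field $h\ge0$, integrate by parts in $\phi_x$ and sum over $x$. With $u=u_{t,h}$ this gives
\begin{equation}\label{sd}
\int h=(t+a_\ep)\int u+\int\la\phi_x^3\ra\,dx,\qquad
\la\phi_x^3\ra=u(x)^3+3u(x)\Gamma_{t,h}(x,x)+\la\phi_x;\phi_x;\phi_x\ra .
\end{equation}
Take $h$ constant, use \eqref{tree}, and let $h\to0$. We get $1\ge(t-e_t)\chi_t$. Then $\|G_t-C_t\|_2^2\le O(1)\|G_t-C_t\|_1\le O(1)/t\le O(1)g$, which completes \eqref{uv}.

For $0<k\le\ep^{-1}$ let $w(x)=\cosh(k|x_1|)$ and $Y(t)=\int(w-1)G_t$. By \eqref{linres}, $-\partial_tG_t\le G_t*G_t$. Since $G_t$ is even and $w(x+y)+w(x-y)\le2w(x)w(y)$, it follows that
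\[
-Y'\le(\chi_t+Y)^2-\chi_t^2=Y(2\chi_t+Y).
\]
Put $\Theta(t)=\exp\int_{t_0}^t2(s-e_s)^{-1}ds$, which is of order $t^2$. Then $(1/(Y\Theta))'\le1/\Theta$. For $t+a_\ep>0$ the Griffiths inequality gives $G_t\le C_{t+a_\ep}$, so that $\limsup_{t\to\infty}t^2Y(t)\le2k^2$. Integrating from $t$ to $\infty$,
\[
\frac1{Y(t)\Theta(t)}\ge\frac c{k^2}-\frac{O(1)}t .
\]
Thus $Y(t)\le O(1)k^2/t^2$ when $k^2/t$ is small enough. Taking $k\to0$ and $k=c\sqrt t$, in each coordinate, gives \eqref{decay}. For the last statement, use the bound $\chi_s\le\bar\chi$ to define $\Theta$ on $[\mu,t_0]$, and take $k$ a small constant.
\end{proof}

\subsection{Non-Perturbative Bound I: Large Fields}

The next lemma fails for the free field, and is the source of the screening. The expected exponent is $1/3$, in line with the quartic tails of the continuum measure \cite{HS}. We need only some exponent below $1$, but on the lattice and uniformly in $\ep$.

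\begin{lemma}\label{large}
For fixed $\mu$ and all $H\ge1$, $\ m_\mu(H)\le O(1)H^{19/20}$.
\end{lemma}

\begin{proof}
We first show that for $t$ large and $t\le\ep^{-2}$,
\begin{equation}\label{gain}
t\,\chi_t(t^2)\le1-c\,t^{-9/10}.
\end{equation}
Let $\square$ be a lattice cube of side between $t^{-1/2}$ and $2t^{-1/2}$, and $q$ its volume. Put
\[
\alpha=t^{1/10},\qquad \kappa^2=\alpha\,t^{(d-2)/2},\qquad h=t\kappa\,1_\square\le t^2,\qquad u=u_{t,h},\qquad \psi=G_th .
\]
Then $\psi\le2\kappa$ and $\int\psi\le2\kappa q$, and
\[
\int h\psi\le O(1)\alpha,\qquad \kappa^2\chi_t\le2\alpha g,\qquad \kappa^4q\le O(1)\alpha^2g .
\]
In any field $sh$ with $0\le s\le1$, GHS gives $\la\phi_x\ra\le\psi_x$ and $\la\phi_x\phi_w\ra\le G_t(x-w)+\psi_x\psi_w$. Hence, by \eqref{tree} and \eqref{uv},
\begin{align*}
G_t(0)-\Gamma_{t,h}(x,x)&=-\int_0^1ds\int h(z)\la\phi_x;\phi_x;\phi_z\ra_{t,sh}\,dz\\
&\le6\Big(1+\int h\psi\Big)\int\big(G_t(x-w)+\psi_x\psi_w\big)^2\psi_w^2\,dw\le O(1)\alpha^3g\,\kappa^2,\\
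-\int\la\phi_x;\phi_x;\phi_x\ra_{t,h}\,dx&\le6\iint\big(G_t(x-w)+\psi_x\psi_w\big)^3u(w)\,dx\,dw\\
&\le6\|G_t\|_3^3\int u+O(1)\alpha^2g\,\kappa^3q .
\end{align*}
We have $\alpha^3g\le t^{-1/5}$ and $e_t=o(\kappa^2)$. Inserting these bounds in \eqref{sd} and using \eqref{uv}, we find, as $t\to\infty$,
\[
t\kappa q\ge t\int u+\int u^3-o(\kappa^3q).
\]
Suppose that $\int u\ge\kappa q/2$. By \eqref{decay}, the integral of $\psi$ outside a cube of volume $O(1)q$ is at most $\kappa q/4$. So the integral of $u$ inside that cube is at least $\kappa q/4$, and H\"older's inequality gives $\int u^3\ge c\kappa^3q$. Therefore
\[
\int u\le\kappa q\,(1-c\kappa^2/t).
\]
This also holds if $\int u<\kappa q/2$, since $\kappa^2=o(t)$. On the other hand GHS gives $u\ge\Gamma_{t,t^2}h$, so that $\int u\ge t\kappa q\,\chi_t(t^2)$. As $\kappa^2\ge t^{1/10}$, this proves \eqref{gain}.

Let $H$ be large, $H\le\ep^{-4}$, and $t=\sqrt H$. Apply \eqref{res} with $V=\mu$, $U=t-\mu$ and $h=K=H$:
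\[
\big(1-(t-\mu)\chi_t(H)\big)\,m_\mu(H)\le m_t(H)+\chi_t(H)H\le4t .
\]
By \eqref{gain}, $m_\mu(H)\le O(1)t^{19/10}$, as required.

For $H\ge\ep^{-4}$, use \eqref{sd} at mass $\mu$ and the Griffiths inequality $\la\phi_x^3\ra\ge\la\phi_x\ra^3$. With $m=m_\mu(H)$ they give $H\ge m^3-O(1)\ep^{-1}m$, so $m\le O(1)H^{1/3}$. Bounded $H$ follows by monotonicity.
\end{proof}

\begin{lemma}\label{local}
For every set $X$ of sites, of volume $|X|$, and every constant $k>0$,
\begin{equation}\label{locG}
G_\mu1_X\le\frac{m_\mu(k)}k\,e^{k\,m_\mu(k)|X|}.
\end{equation}
Fix constants $\mu$, $h\ge0$ and $b$. If the real functions $V',J'$ are bounded by $b$ and supported in $n$ blocks, then
\begin{equation}\label{locZ}
\Big|\log\frac{Z(\mu+V',h+J')}{Z(\mu,h)}\Big|\le O(1)\,n .
\end{equation}
\end{lemma}

\begin{proof}
All moments of $\nu_{\mu,0}$ are non-negative. Hence
\[
k\,G_\mu1_X(x)\le\la\phi_xe^{k\phi(1_X)}\ra_{\mu,0}=u_{\mu,k1_X}(x)\,\la e^{k\phi(1_X)}\ra_{\mu,0},
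\]
and \eqref{locG} follows from $u_{\mu,s1_X}\le m_\mu(k)$ for $0\le s\le k$.

For \eqref{locZ}, switch on first $V'$ and then $J'$. Put $\mu'=\mu-b$. During the second step $|\la\phi_x\ra|\le m_{\mu'}(h+b)\le O(1)$, by FKG and Lemma \ref{large}. During the first step we need $|\la\phi_x^2\ra-c_\ep|\le O(1)$. Fix $t\ge\max(t_0,\mu+b)$. The Griffiths and GHS inequalities give
\[
G_t(0)\le\la\phi_x^2\ra\le G_{\mu'}(0)+m_{\mu'}(h)^2,
\]
and $|G_t(0)-c_\ep|\le O(1)$ by \eqref{bfs}. Let $s=t-\mu'$ and $\psi=G_t*G_{\mu'}$. By \eqref{linres},
\[
G_{\mu'}\le G_t+s\psi,\qquad \psi\le\|G_t\|_2^2+s\,G_t*\psi .
\]
Write $G_t=G'+G''$, where $G'$ is the restriction of $G_t$ to $\{G_t\le N,\ |x|\le N\}$. By Lemma \ref{twopoint}, $s\|G''\|_1\le\frac12$ for a large constant $N$. By \eqref{locG} and Lemma \ref{large}, $G'*\psi\le O(1)$. Thus $\|\psi\|_\infty\le O(1)+\frac12\|\psi\|_\infty$, and $G_{\mu'}(0)\le c_\ep+O(1)$.
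\end{proof}

\subsection{Non-Perturbative Bound II: Screening}

We now show that the effect of a field as large as $\ep^{-7}$ is bounded at any fixed distance from its support.

\begin{lemma}\label{screen}
Fix $\mu$ and $r\in(0,1]$. Let $\Omega$ be a set of sites of diameter at most $2$, and $j(y)=e^{-\dist(y,\Omega)}$. Then $G_\mu j\le O(1)$. For every function $V\ge\mu$, every $0\le H\le\ep^{-7}$ and every $x$ with $\dist(x,\Omega)\ge r$,
\[
u_{V,H1_\Omega}(x)\le O(1)\,\big(G_Vj(x)\big)^{3/4}.
\]
\end{lemma}

\begin{proof}
The bound on $G_\mu j$ follows by summing \eqref{locG} over blocks. In particular $G_Vj\le O(1)(G_Vj)^{3/4}$.

We lower the field step by step, while enlarging its support. Let $\beta=1/100$, $H_0=H$, $\Omega_0=\Omega$, and
\[
H_{n+1}=H_n^{1-2\beta},\qquad \Omega_{n+1}=\{y:\dist(y,\Omega_n)\le H_n^{-\beta/4}\},\qquad h_n=H_n1_{\Omega_n}.
\]
We stop at the first $n$ with $H_n<H_*$, where $H_*$ is a large constant. The sum of $H_n^{-\beta/4}$ over the steps performed is at most $r/2$ if $H_*$ is large. So $x\notin\Omega_n$ and $1_{\Omega_n}\le e\,j$ throughout.

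Consider one step. Put $t=H_n^\beta$ and $U=t1_{\Omega_{n+1}}$. By Lemma \ref{large}, $u_{V,h_n}\le m_\mu(H_n)\le H_n^{1-4\beta}$, so that $Uu_{V,h_n}\le H_n^{-\beta}h_{n+1}$. Apply \eqref{res} with $K=h_{n+1}$, and then \eqref{ghs}:
\begin{equation}\label{step}
u_{V,h_n}\le(1+H_n^{-\beta})\,u_{V,h_{n+1}}+H_n\,G_{V+U}1_{\Omega_n}.
\end{equation}
For the last term we use the transpose of \eqref{linres}, in the form
\[
G_{V+U}\le G_{V+t}+G_{V}\,(t-U)\,G_{V+t}.
\]
The function $t-U$ vanishes on $\Omega_{n+1}$. For $y\notin\Omega_{n+1}$ we have $\sqrt t\,\dist(y,\Omega_n)\ge H_n^{\beta/4}$. Since $G_{V+t}\le G_{\mu+t}$ and $\mu+t\le\ep^{-2}$, the bound \eqref{decay} gives, for $H_*$ large,
\[
G_{V+t}1_{\Omega_n}(y)\le O(1)\,e^{-c\sqrt t\,\dist(y,\Omega_n)}\le H_n^{-8}j(y).
\]
At $y=x$ the left side is also at most $e\,G_Vj(x)$, hence at most $H_n^{-2}(e\,G_Vj(x))^{3/4}$. The last term of \eqref{step} is therefore bounded at $x$ by $O(1)H_n^{-1}(G_Vj(x))^{3/4}$.

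The product of the factors $1+H_n^{-\beta}$ and the sum of the $H_n^{-1}$ are bounded. When the iteration stops, $u_{V,h_n}\le G_Vh_n\le eH_*G_Vj$. This proves the lemma.
\end{proof}

\subsection{The Mixing Condition}

Call a pinning \emph{bounded} if its values are at most $\ep^{-4}$ in modulus. Write $\nu^\eta$ for $\nu_{\mu,h}$ conditioned on $\eta$, and $\nu_X^\eta$ for its marginal on a set $X$ of sites.

First we check that the conditioning on $\cE$ is harmless. Fix $\mu,h$, let $\eta$ be a bounded pinning (possibly empty), and let $s$ be the largest $L^4(\nu^\eta)$ norm of an unpinned $\phi_x$. Integration by parts gives
\[
\big\la\phi_x\big(\phi_x^3+(\mu+a_\ep)\phi_x-\Delta\phi_x-h\big)\big\ra=\ep^{-d},
\]
so that $s^4\le\ep^{-d}+O(1)(\ep^{-2}s^2+\ep^{-6}s)$ and $s\le O(1)\ep^{-2}$. By Markov's inequality,
\begin{equation}\label{trunc}
\nu^\eta(\cE)\ge1-O(1)L^d\ep^5 .
\end{equation}
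Let $P=\nu_{\mu,h}(\,\cdot\mid\cE)$. On bounded $\omega_v$, the density $dP_v^\eta/d\nu_v^\eta=\nu^{\eta,\omega_v}(\cE)/\nu^\eta(\cE)$ thus tends to $1$ uniformly as $\ep\to0$ at fixed $L$. So it suffices to prove \eqref{mix} for the laws $\nu_v^\eta$ with bounded pinnings, with $\delta/2$ in place of $\delta$.

Lemma \ref{screen} controls means. To control laws, we reveal the field progressively. This is a local form of Eldan's stochastic localization \cite{El}.

\begin{lemma}\label{renyi}
Fix $\mu$, $r\in(0,1]$ and $n$. Let $\eta,\eta'$ be bounded pinnings of the same set, which differ on at most $n$ blocks. Let $X$ be a subset of an unpinned block, at distance at least $3r$ from these $n$ blocks. Then
\[
\int\Big(\frac{d\nu_X^\eta}{d\nu_X^{\eta'}}\Big)^2d\nu_X^{\eta'}\le O(1),\qquad\text{uniformly in }h\in\mathbb R .
\]
\end{lemma}

\begin{proof}
For $s\ge0$ let $X_s$ be the set of sites within distance $r_s=r(1+s)^{-1/10}$ of $X$, and let $V_s=\mu+\int_0^s1_{X_{s'}}ds'$. On the unpinned sites consider the process
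\[
dY_s=1_{X_s}(\phi\,ds+dB_s),\qquad Y_0=0,
\]
where the $B(x)$ are independent Brownian motions of variance $\ep^{-d}$ per unit time. Given the path of $Y$ up to time $s$, the law of $\phi$ is the pinned measure with mass $V_s$ and field $h+Y_s$. Let $b_s$ be the difference between the means of this measure for $\eta$ and for $\eta'$, at the same $Y_s$, restricted to the unpinned sites of $X_s$.

In its own filtration, the drift of $Y$ is $1_{X_s}$ times the conditional mean of $\phi$. By Girsanov's formula, the likelihood ratio of the two laws of $Y$ is the exponential martingale of $b$. If $\int_0^\infty\|b_s\|_2^2ds\le I$ for every path, its second moment is at most $e^I$. On $X$ we have $\phi=\lim Y_s/s$, so $\phi|_X$ is a function of $Y$. Jensen's inequality then gives
\begin{equation}\label{gir}
\int\Big(\frac{d\nu_X^\eta}{d\nu_X^{\eta'}}\Big)^2d\nu_X^{\eta'}\le e^I,\qquad
\operatorname{Ent}(\nu_X^\eta\,|\,\nu_X^{\eta'})\le\frac12\,\E^\eta\int_0^\infty\|b_s\|_2^2\,ds .
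\end{equation}

A pinning amounts to setting $\phi$ to zero on the pinned sites, and adding a field of size at most $2d\ep^{-6}$ on their neighbours. For a block $w$ where $\eta\ne\eta'$, let $\Omega_w$ be its $\ep$-neighbourhood and $j_w=e^{-\dist(\cdot,\Omega_w)}$. The two fields differ by at most $\ep^{-7}\sum_w1_{\Omega_w}$. Apply FKG and \eqref{dss}, restore the pinned sites by the Griffiths inequality, and use \eqref{ghs} and Lemma \ref{screen}. For all $h$ and $Y_s$ we obtain
\begin{equation}\label{drift}
|b_s(x)|\le2\sum_wu_{V_s,\,\ep^{-7}1_{\Omega_w}}(x)\le O(1)\sum_w\big(G_{V_s}j_w(x)\big)^{3/4},
\end{equation}
with a constant depending only on $\mu$ and $r$.

Let $x\in X_s$. Every site within $r_s$ of $x$ is within $2r_s$ of $X$, so at such a site $V_s\ge t:=\mu+2^{-10}(1+s)-1$. For large $s$, apply \eqref{linres} with $U=(t-V_s)_+$, and then the first bound in \eqref{decay}:
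\[
G_{V_s}j_w(x)\le\chi_t+(t-\mu)\|G_\mu j_w\|_\infty\int_{|y|>r_s}G_t(y)\,dy\le\frac{O(1)}{t\,r_s^2}\le O(1)(1+s)^{-4/5}.
\]
For bounded $s$ the same bound follows from $G_\mu j_w\le O(1)$. Hence
\begin{equation}\label{drift2}
|b_s|\le O(1)\,n\,(1+s)^{-3/5},
\end{equation}
again with a constant depending only on $\mu$ and $r$. This is square integrable in $s$, and $|X_0|\le3^d$.
\end{proof}

\begin{prop}\label{mixing}
For every $\mu$ there is $h_*(\mu)$ with the following property. If $\mu>\mu_c$, or if $h\ge h_*(\mu)$, then there are $R,M$ such that $\nu_{\mu,h}(\,\cdot\mid\cE)$ is $(R,M)$-mixing for all large $L$ and all $\ep\le\ep_0(L)$.
\end{prop}

\begin{proof}
Let $R\ge3$, and apply Lemma \ref{renyi} with $X$ the block $v$ and $r=1/2$. It gives the second condition in \eqref{mix}. We prove the first.

\emph{The case $\mu>\mu_c$.} For large $L$ and $\ep\le\ep_0(L)$, $\chi_\mu$ is bounded by a constant. By Lemma \ref{twopoint}, $G_\mu j_w\le O(1)e^{-cR}$ on $X_0$ for every $w\in\partial N_v$. By \eqref{drift} and \eqref{drift2},
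\[
|b_s|\le O(1)R^d\min\big(e^{-cR},(1+s)^{-3/5}\big),
\]
with constants independent of $R$. So we may take $I=O(1)R^{2d}e^{-cR}$, and for large $R$
\begin{equation}\label{expmix}
\|\nu_v^\eta-\nu_v^{\eta'}\|\le(e^I-1)^{1/2}\le O(1)e^{-cR}\le\delta/2 .
\end{equation}

\emph{The case of large $h$.} Take $R=3$. By the triangle inequality we may assume that $\eta=\ep^{-4}$ on the whole shell, so that $\eta\ge\eta'$. We must show that $\|\nu_v^\eta-\nu_v^{\eta'}\|$ is arbitrarily small when $h$ is large. By Pinsker's inequality it suffices to bound the entropy in \eqref{gir}.

By FKG, $b_s\ge0$, the conditional means increase with $Y_s$, and $Y_s$ is stochastically larger under $\eta$ than under $\eta'$. Hence $\E^\eta b_s\le\la\phi\ra^\eta-\la\phi\ra^{\eta'}=b_0$ on the unpinned sites of $X_0$. With \eqref{drift2} we get, for any $s_0\ge1$,
\begin{equation}\label{ent}
\operatorname{Ent}(\nu_v^\eta\,|\,\nu_v^{\eta'})\le O(1)\Big(s_0^{-1/5}+s_0\int b_0\Big).
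\end{equation}

Let $r'>0$ be small, and let $w$ be an unpinned block meeting $X_0$. Let $X'$ be the set of sites of $w$ at distance at least $3r'$ from the other blocks. Since $b_0\le O(1)$, the set $w\setminus X'$ contributes at most $O(1)r'$ to $\int b_0$. The set $X'$ contributes at most $\la\Xi\ra^\eta-\la\Xi\ra^{\eta'}$, where
\[
\Xi=\phi(1_{X'})-m_\mu(h)|X'| .
\]
Without pinning, $\la\Xi^2\ra_{\mu,h}\le\chi_\mu(h)$. By \eqref{trunc} there is therefore a bounded pinning $\eta''$ of $Q$ with $\la\Xi^2\ra^{\eta''}\le2\chi_\mu(h)$. Compare $\eta$ and $\eta'$ with $\eta''$ by Lemma \ref{renyi}, applied with $X'$, $r'$ and $n=7^d$. The Cauchy--Schwarz inequality gives
\[
|\la\Xi\ra^\eta|+|\la\Xi\ra^{\eta'}|\le M(r')\,\chi_\mu(h)^{1/2},
\]
where $M(r')$ does not depend on $h$. By \eqref{ghs} and Lemma \ref{large}, $\chi_\mu(h)\le m_\mu(h)/h\le O(1)h^{-1/20}$. So \eqref{ent} is made arbitrarily small by choosing first $s_0$ large, then $r'$ small, then $h$ large.
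\end{proof}

\subsection{Final Bounds and Proof of Theorem \ref{main}}

By symmetry we may assume $h_0\ge0$.

\medskip\noindent\emph{Step 1: the points covered by Proposition \ref{mixing}.} Let $P=\nu_{\mu_0,h_0}(\,\cdot\mid\cE)$. For complex $\mu,h,f$ with $|\mu-\mu_0|,\,|h-h_0|,\,\|f\|_\infty\le\rho\le1/8$, put
\[
F_v=e^{\xi_v}-1,\qquad \xi_v=\int_v\Big[(h-h_0+f)\phi-\tfrac12(\mu-\mu_0)(\phi^2-c_\ep)\Big].
\]
By convexity $|F_v|\le8\rho\,e^{|\xi_v|/(8\rho)}$, so that
\[
|F_v|^2\le(8\rho)^2\sum_{\pm,\pm}\exp\frac{\pm\Re\xi_v\pm\Im\xi_v}{4\rho}.
\]
Each exponential changes the mass and the field by at most $1$ in the block $v$. By \eqref{locZ} and \eqref{trunc}, $\E_P\prod_{v\in A}|F_v|^2\le(O(1)\rho)^{2|A|}$. Hence Proposition \ref{cluster} applies, with a small $\rho$ independent of $\ep$ and $L$.

Let $\ell(\mu,h,f)=\sum_X\Phi(X)$. Then $|\ell|\le aL^d$. Changing $f$ in one block changes $\ell$ by at most $2a$. By the Schwarz lemma, setting $f$ to zero in the block $v$ changes $\ell$ by at most $2a\rho^{-1}\sup_v|f|$. In particular
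\[
|\ell(\mu,h,f)-\ell(\mu,h,0)|\le2a\rho^{-1}\|f\| .
\]
If $X$ does not touch the boundary of the fundamental cube, then $\Phi(X)$ does not depend on $L$, and for $f=0$ it is translation invariant. Compare two sizes $L<L'$ at the same $\ep\le\min(\ep_0(L),\ep_0(L'))$. By the exponential weight in \eqref{clus}, the two values of $L^{-d}\ell(\mu,h,0)$ differ by an amount which tends to $0$ as $L\to\infty$, uniformly in $\ep$ and $L'$. The same holds for $\ell(\mu,h,f)-\ell(\mu,h,0)$. This is clear when $f$ is supported in finitely many blocks, and follows for $f\in\cX$ from the Schwarz bound.

Now let $\ep\to0$ at fixed $L$. By \eqref{trunc} and \eqref{locZ}, $e^\ell$ has the same limit as $Z(\mu,h+f)/Z(\mu_0,h_0)$. The functions $\ell$ are holomorphic, uniformly bounded and vanish at $(\mu_0,h_0,0)$, so they converge too. This proves the holomorphy, the bounds and the convergence for $\cW_L$ and for $p_L-p_L(\mu_0,h_0)$. The constants $p_L(\mu_0,h_0)$ are bounded by \eqref{locZ}.

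\medskip\noindent\emph{Step 2: arbitrary $h_0>0$.} We propagate analyticity from large fields, following an idea of Lebowitz and Penrose \cite{LP}.

Let $\mu\ge\mu_0-1$ be real, $\Re J\ge b>0$ and $|J|\le b'$. By the Lee--Yang theorem, $\zeta\mapsto u_{\mu,\,\Re J+\zeta\Im J}(x)$ is holomorphic with non-negative real part in the strip $|\Re\zeta|<b/b'$. Its value at $0$ is real and at most $m_{\mu_0-1}(b')$. Carath\'eodory's inequality then bounds its value $u_{\mu,J}(x)$ at $\zeta=i$, uniformly in $\ep$ and $L$. Integrating in $J$, we see that for real $\mu$ near $\mu_0$ the functions $p_L$ and $\cW_L$ are holomorphic in $\Re h>h_0/2$, $\|f\|<h_0/4$. They are bounded for bounded $h$, uniformly in $\mu$ and $L$.

Choose $h_1\ge\max(h_0,h_*(\mu_0))$, and let $\rho<h_0/4$ be given by Step 1 at $(\mu_0,h_1)$. Let $h(\zeta)$ map the unit disc conformally onto $\Re h>h_0/2$, with $h(0)=h_1$ and $h(\zeta_0)=h_0$. Expand either $\cW_L$ or $p_L-p_L(\mu_0,h_1)$ as $\sum_nA_n(\mu,f)\zeta^n$.

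By Step 1, the $A_n$ are holomorphic for $|\mu-\mu_0|<\rho$, $\|f\|<\rho$, and converge as $L\to\infty$. They obey $|A_n|\le O(1)\sigma^{-n}$ there, for some $\sigma\in(0,1)$. Fix $\vartheta$ with $\max(\sigma,|\zeta_0|)<\vartheta<1$. For real $\mu$ we have just shown that $|A_n|\le O(1)\vartheta^{-n}$. The two-constants theorem gives
\[
|A_n(\mu,f)|\le O(1)\,\big(\vartheta^{1-\varpi(\mu)}\sigma^{\varpi(\mu)}\big)^{-n},
\]
where $\varpi$ is the harmonic measure of the circle in the disc $|\mu-\mu_0|<\rho$ slit along $[\mu_0-\rho/2,\mu_0+\rho/2]$. Since $\varpi(\mu)\to0$ as $\mu\to\mu_0$, the series converges in a complex neighbourhood of $(\mu_0,\zeta_0)$, uniformly in $L$ and $f$. Its sum is the required extension, and converges as $L\to\infty$.

It remains to fix the additive constant in the pressure. The $p_L$ are convex, locally uniformly bounded, and vanish at $(0,0)$. Their gradients converge on $\cD$, hence almost everywhere. So $p_L$ converges on all of $\mathbb R^2$.

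\medskip\noindent\emph{Step 3: the singular half-line.} This is the classical mean-field bound \cite{GJ}. By GHS the limit
\[
\chi^*(\mu)=\lim_{h\downarrow0}h^{-1}\partial_hp(\mu,h)\in[0,\infty]
\]
exists, and by the Griffiths inequality it decreases in $\mu$. Let $\mu>\mu_c$. In \eqref{locG} let $\ep\to0$, then $L\to\infty$, then $k\to0$, and finally let $X$ grow. Because of the uniform exponential decay in Lemma \ref{twopoint}, this gives $\limsup_L\lim_\ep\chi_\mu\le\chi^*(\mu)$.

By \eqref{linres}, $\chi_{\mu-s}\le\chi_\mu/(1-s\chi_\mu)$ if $s\chi_\mu<1$. Thus $s\chi^*(\mu)<1$ implies $\mu-s\ge\mu_c$, that is,
\[
\chi^*(\mu)\ge(\mu-\mu_c)^{-1}.
\]
Hence $\chi^*(\mu)=\infty$ for all $\mu\le\mu_c$. The even function $p(\mu,\cdot)$ is then not twice differentiable at $h=0$. Theorem \ref{main} is proved. \qed

\subsection{Summation of the Feynman Series}

We prove Corollary \ref{borel}. For a Hermite function $f$, the map $\lambda\mapsto f_\lambda\in\cX$ of \eqref{scaling} is holomorphic in $\Re\lambda>0$. By Theorem \ref{main}, $S$ is analytic on $(0,\lambda_c)$.

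At weak coupling the infinite-volume state is the same for periodic and for free boundary conditions. This is a standard consequence of the cluster expansion \cite{GJS}. It also follows from \eqref{expmix}, whose proof applies to any fixed finite union of blocks. We can therefore use the theorem of \cite{EMS}: for some $x_0$, the function $S$ is holomorphic in $\Re(1/\lambda)\ge x_0$, satisfies $|S(\lambda)-s_0|\le O(1)|\lambda|$ there, and equals $\lambda^{-1}\int_0^\infty e^{-t/\lambda}\cB(t)dt$ there.

The rest is Lindel\"of's summation method \cite{Ha}. Formula \eqref{sum} is clear for constants, so we may assume $s_0=0$. The function $\Psi(w)=S(1/w)/w$ is then $O(|w|^{-2})$ in $\Re w\ge x_0$, and is holomorphic near $(1/\lambda_c,\infty)$. Laplace inversion gives
\[
\cB(t)=\frac1{2\pi i}\int_\cC e^{wt}\,\Psi(w)\,dw,
\]
where $\cC$ is the line $\Re w=x_0$. Let $x=1/\lambda>1/\lambda_c$. Increasing $x_0$, we may assume $x<x_0$. Deform $\cC$ by a thin rectangular detour around $[x,x_0]$, passing to the left of $x$. By Fubini's theorem,
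\[
\int_0^\infty e^{-xt}\,t^{-\gamma t}\,\cB(t)\,dt=\frac1{2\pi i}\int_\cC\Psi(w)\,E_\gamma(w-x)\,dw,\qquad E_\gamma(\zeta)=\int_0^\infty e^{\zeta t}\,t^{-\gamma t}\,dt .
\]
For $\zeta\in\cC-x$, either $\Re\zeta\le-c$ or $|\Im\zeta|\ge c$. In the second case, for small $\gamma$, rotate the $t$ integral to $t=\pm is$, with the sign of $\Im\zeta$. There the integrand has modulus $e^{-s(|\Im\zeta|-\gamma\pi/2)}$. In both cases $E_\gamma(\zeta)$ is uniformly bounded and tends to $-1/\zeta$ as $\gamma\to0$. By dominated convergence, and closing $\cC$ to the right, the limit of the integral is $\Psi(x)=\lambda S(\lambda)$. This proves \eqref{sum}.

Finally, let $\mu>\mu_c$ and $\cW=\lim_L\cW_L$. By Step 1, $\cW(\mu,0;\cdot)$ is holomorphic on the convex set $\{f\in\cX:\|f\|_\infty<\rho\}$. Hermite functions span a dense subspace of $\cX$, so \eqref{sum} determines $\cW(\mu,0;\cdot)$ on this set. Let $\theta_n$ be continuous compactly supported functions with values in $[0,1]$, equal to $1$ on $[-n,n]^2$. The locality of $\Phi$ and \eqref{clus} give
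\[
\cW(\mu,h;f)=\lim_{n\to\infty}\big[\cW(\mu,0;f+h\theta_n)-\cW(\mu,0;h\theta_n)\big]\qquad\text{for }|h|,\ \|f\|<\rho/2 .
\]
The Schwinger functions are thus determined on an open subset of $\cD$. They are analytic and $\cD$ is connected, so they are determined on all of $\cD$. \qed

\begin{thebibliography}{99}\small

\bibitem{RW} V. Rivasseau and Z. Wang, Corrected loop vertex expansion for $\Phi^4_2$ theory, J. Math. Phys. 56 (2015) 062301, arXiv:1406.7428.

\bibitem{Riv} V. Rivasseau, Multiscale loop vertex expansion for cumulants, the $\phi^4_2$ model, arXiv:2608.27188.

\bibitem{EMS} J.-P. Eckmann, J. Magnen and R. S\'en\'eor, Decay properties and Borel summability for the Schwinger functions in $P(\Phi)_2$ theories, Commun. Math. Phys. 39 (1975) 251.

\bibitem{MS} J. Magnen and R. S\'en\'eor, Phase space cell expansion and Borel summability for the Euclidean $\phi^4_3$ theory, Commun. Math. Phys. 56 (1977) 237.

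\bibitem{SSV} M. Serone, G. Spada and G. Villadoro, $\lambda\phi^4$ theory I: the symmetric phase beyond NNNNNNNNLO, JHEP 08 (2018) 148, arXiv:1805.05882.

\bibitem{GJ} J. Glimm and A. Jaffe, $\phi^4_2$ quantum field model in the single-phase region: differentiability of the mass and bounds on critical exponents, Phys. Rev. D 10 (1974) 536.

\bibitem{BD} R. Bauerschmidt and B. Dagallier, Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures, Commun. Pure Appl. Math. 77 (2024) 2579, arXiv:2202.02295.

\bibitem{Gr} R. B. Griffiths, Nonanalytic behavior above the critical point in a random Ising ferromagnet, Phys. Rev. Lett. 23 (1969) 17.

\bibitem{SG} B. Simon and R. B. Griffiths, The $(\phi^4)_2$ field theory as a classical Ising model, Commun. Math. Phys. 33 (1973) 145.

\bibitem{Sp} T. Spencer, The mass gap for the $P(\phi)_2$ quantum field model with a strong external field, Commun. Math. Phys. 39 (1974) 63.

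\bibitem{Ott} S. Ott, Weak mixing and analyticity of the pressure in the Ising model, Commun. Math. Phys. 377 (2020) 675, arXiv:1905.12928.

\bibitem{DSS} J. Ding, J. Song and R. Sun, A new correlation inequality for Ising models with external fields, Probab. Theory Relat. Fields 186 (2023) 477, arXiv:2107.09243.

\bibitem{DG} L. D'Alimonte and L. Gassmann, Uniform analyticity of local observables in FK-percolation and analyticity of the Ising spontaneous magnetisation, arXiv:2604.18558.

\bibitem{AJ} K. Anand and M. Jerrum, Perfect sampling in infinite spin systems via strong spatial mixing, SIAM J. Comput. 51 (2022) 1280.

\bibitem{DS} R. L. Dobrushin and S. B. Shlosman, Completely analytical interactions: constructive description, J. Stat. Phys. 46 (1987) 983.

\bibitem{MW} A. Moinat and H. Weber, Space-time localisation for the dynamic $\Phi^4_3$ model, Commun. Pure Appl. Math. 73 (2020) 2519.

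\bibitem{Si} B. Simon, \emph{The $P(\phi)_2$ Euclidean (Quantum) Field Theory}, Princeton University Press, 1974.

\bibitem{Park} Y. M. Park, Convergence of lattice approximations and infinite volume limit in the $(\lambda\phi^4-\sigma\phi^2-\tau\phi)_3$ field theory, J. Math. Phys. 18 (1977) 354.

\bibitem{GJS2} J. Glimm, A. Jaffe and T. Spencer, Phase transitions for $\phi^4_2$ quantum fields, Commun. Math. Phys. 45 (1975) 203.

\bibitem{FSS} J. Fr\"ohlich, B. Simon and T. Spencer, Infrared bounds, phase transitions and continuous symmetry breaking, Commun. Math. Phys. 50 (1976) 79.

\bibitem{Aiz} M. Aizenman, Geometric analysis of $\phi^4$ fields and Ising models, Commun. Math. Phys. 86 (1982) 1.

\bibitem{BFS} D. Brydges, J. Fr\"ohlich and A. Sokal, A new proof of the existence and nontriviality of the continuum $\varphi^4_2$ and $\varphi^4_3$ quantum field theories, Commun. Math. Phys. 91 (1983) 141.

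\bibitem{KP} R. Koteck\'y and D. Preiss, Cluster expansion for abstract polymer models, Commun. Math. Phys. 103 (1986) 491.

\bibitem{HS} M. Hairer and R. Steele, The $\Phi^4_3$ measure has sub-Gaussian tails, J. Stat. Phys. 186 (2022) 38.

\bibitem{El} R. Eldan, Thin shell implies spectral gap up to polylog via a stochastic localization scheme, Geom. Funct. Anal. 23 (2013) 532.

\bibitem{LP} J. L. Lebowitz and O. Penrose, Analytic and clustering properties of thermodynamic functions and distribution functions for classical lattice and continuum systems, Commun. Math. Phys. 11 (1968) 99.

\bibitem{GJS} J. Glimm, A. Jaffe and T. Spencer, The particle structure of the weakly coupled $P(\phi)_2$ model and other applications of high temperature expansions, in \emph{Constructive Quantum Field Theory}, Lecture Notes in Physics 25, Springer, 1973.

\bibitem{Ha} G. H. Hardy, \emph{Divergent Series}, Oxford University Press, 1949.

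\end{thebibliography}

\end{document}
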